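\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\dv}{div}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
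\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\fppf}{\mathrm{fppf}}

\begin{document}

\title{Divisibility of the Albanese kernel\\ at unramified places of good reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective variety with good reduction over a finite unramified extension of $\Q_p$, with $p$ odd. Gazaki and Hiranouchi asked whether the Albanese kernel of $X$ is $p$-divisible. We answer this for every such $X$. The Albanese kernel is the direct sum of a divisible group and the flat cohomology of a finite group scheme dual to the torsion of the geometric N\'eron--Severi group. Consequently, a variety over a number field has divisible Albanese kernel at almost all places if and only if its geometric N\'eron--Severi group is torsion-free. The proof attaches a regular $1$-form on the special fibre to a character of the Chow group, without assuming that the character comes from the Brauer group.
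\end{abstract}

\section{Introduction}

Let $k$ be a finite extension of $\Q_p$, and let $X$ be a smooth projective geometrically connected variety over $k$. Its Chow group of zero-cycles has subgroups
\[
\CH_0(X)\supseteq F^1(X)\supseteq F^2(X),
\]
the kernels of the degree map and of the Albanese map. The group $F^2(X)$ can be very large, but Colliot-Th\'el\`ene \cite{CT95} and Raskind--Spiess \cite{RS00} conjectured that it is the direct sum of a divisible group and a finite group.

For a variety over a number field, the non-divisible parts at all the places enter the local-to-global conjecture for zero-cycles. As explained in \cite[\S 1.1]{GH21}, that conjecture and those of Bloch and Beilinson together force almost all of these parts to vanish, at least for a product of two curves or a K3 surface. This led Gazaki and Hiranouchi to study the following case of \cite[Question 1.2]{GH21}.

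\begin{question}
Suppose that $k/\Q_p$ is unramified and that $X$ has good reduction. Is $F^2(X)$ $p$-divisible?
\end{question}

For odd $p$, they obtained a positive answer for products of elliptic curves with at most one supersingular factor, and for some related abelian varieties and torsors. They conjectured it for products of curves, and singled out K3 surfaces as a case beyond their methods. Certain Kummer surfaces have since been studied by reduction to elliptic curves \cite{GL24}. Koll\'ar \cite{Kol04} proved that $F^1(X)=0$ when the special fibre is separably rationally connected.

For general $X$ with good reduction, the prime-to-$p$ part of $\CH_0(X)$ is computed on the special fibre, by Saito--Sato \cite{SS10}. At $p$, the closest earlier result is that of Bright and Newton \cite{BN23}. It shows that Brauer classes have constant evaluation on $X(k)$ if the geometric Picard group is torsion-free, the ramification index is less than $p-1$, and the special fibre has no non-zero $1$-forms. This does not settle the Question, since in general the Brauer group does not detect all non-divisible zero-cycles \cite{PS95}.

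The goal of this paper is to answer the Question for all varieties and all odd $p$. Let $M$ be the torsion subgroup of $\pi_1^{\ab}(\bar X)$. It is a finite Galois module, Cartier dual to $\NS(\bar X)_{\mathrm{tors}}$.

\begin{theorem}[cf.\ Theorem \ref{thm:unramified}]\label{thm:A}
Let $p$ be odd, let $k/\Q_p$ be finite and unramified, and suppose that $X$ has good reduction. Then $M$ extends to a unique finite flat group scheme $\cM$ over $\cO_k$, and
\[
F^2(X)\cong D\oplus H^1_{\fppf}(\cO_k,\cM)
\]
with $D$ divisible. The group $F^2(X)$ is divisible if and only if $M$ is unramified and $M(k)=0$. In particular, it is divisible whenever $\NS(\bar X)$ is torsion-free.
\end{theorem}

There is no restriction on the dimension of $X$, on its Hodge numbers, or on the Newton polygon of its reduction. We also show that $D$ is the kernel in $\CH_0(X)$ of the Brauer--Manin pairing. Over number fields we obtain the following.

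\begin{theorem}[cf.\ Theorem \ref{thm:global}]\label{thm:B}
Let $X$ be a smooth projective geometrically connected variety over a number field $K$. Then $F^2(X_{K_v})$ is divisible for all but finitely many places $v$ if and only if $\NS(\bar X)$ is torsion-free.
\end{theorem}

Both statements are deduced from a result that allows some ramification.

\begin{theorem}[cf.\ Theorem \ref{thm:small}]\label{thm:C}
Suppose that $k/\Q_p$ has ramification index $e<p-1$ and that $X$ has good reduction $Y$. If $h^0(Y,\Omega^1)=h^0(X,\Omega^1)$, then the specialization map $F^2(X)\to F^2(Y)$ is surjective and has divisible kernel.
\end{theorem}

The bound on $e$ is optimal for every $p$, and Theorem \ref{thm:A} is false for $p=2$; see Example \ref{ex:sharp}.

We study an arbitrary finite order character of $\CH_0(X)$ through its restrictions to curves, as in the class field theory of Wiesend \cite{Wie07} and Kerz--Saito \cite{KeS16}. On each curve the character is locally a $p$-adic integral. The main step is to show that the leading terms of the integrands all come from one regular $1$-form on $Y$. This form is modelled on the $1$-form in Kato's refined Swan conductor, which Bright and Newton showed to govern the evaluation of a Brauer class \cite[Theorem B]{BN23}. Here no cohomology class is available, and we prove regularity by restricting to curves built from the Frobenius map.

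In Section \ref{sec:curves} we reduce to residue discs on curves. In Section \ref{sec:form} we construct the leading form, and in Section \ref{sec:small} we prove Theorem \ref{thm:C}. Section \ref{sec:unramified} deals with torsion in the N\'eron--Severi group and proves Theorems \ref{thm:A} and \ref{thm:B}.

\subsection{Notation}
The following conventions are in force until Section \ref{ssec:global}.
\begin{itemize}
\item The field $k$ has ring of integers $\cO$, maximal ideal $\m=(\pi)$, residue field $\F$, and ramification index $e<p-1$. We write $k',k''$ for finite \emph{unramified} extensions of $k$, and $\cO',\m',\F'$, etc.\ for the associated objects. The union of the rings $\cO'$ is $\cO^{\nr}$.
\item Good reduction means that $X$ is the generic fibre of a smooth projective $\cO$-scheme $\cX$. We fix such a model, with special fibre $Y$ of dimension $d\geq 1$, and put $q=h^0(X,\Omega^1)=h^1(X,\cO_X)$. The geometric fibres are $\bar X$ and $\bar Y$.
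\item We fix a $\Z_p$-linear map $\psi:k\to\Q_p/\Z_p$ such that $\psi(a/\pi)=\frac1p\Tr_{\F/\F_p}(\bar a)$ for $a\in\cO$. Put $\psi_{k'}=\psi\circ\Tr_{k'/k}$ and $\bar\psi_{k'}=\frac1p\Tr_{\F'/\F_p}$, so that $\psi_{k'}(a/\pi)=\bar\psi_{k'}(\bar a)$ for $a\in\cO'$.
\item A \emph{character} is a homomorphism $\chi:\CH_0(X)\to\Q/\Z$ of finite order. Its composite with the push-forward $\CH_0(X_{k'})\to\CH_0(X)$ is $\chi_{k'}$.
\item For an abelian group $G$ we put $G/n=G/nG$. For an abelian variety $A$, the full Tate module of its geometric points is $TA$.
\end{itemize}
Since $e<p-1$, we have $e\,v_p(j)<j-1$ for all $j\geq2$. Hence
\begin{equation}\label{eq:estimate}
a\in\pi^m\cO',\quad m\geq1,\quad j\geq 2\qquad\Longrightarrow\qquad a^j/j\in\pi^{m+1}\cO'.
\end{equation}
We also use the standard fact that, for $e<p-1$ and a smooth commutative $\cO'$-group scheme $\cJ$, the logarithm is an isomorphism $\widehat{\cJ}(\m')\cong\m'\Lie\cJ$.

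\section{Reduction to residue discs on curves}\label{sec:curves}

In this section we find generators for the kernel of specialization, and we express the values of a character on them as integrals.

\subsection{The kernel of specialization}

The specialization map $\spe:Z_0(X)\to Z_0(Y)$ is surjective by Hensel's lemma, and it respects rational equivalence \cite[\S 20.3]{Ful98}. Put
\[
S(X)=\ker\bigl(\CH_0(X)\to\CH_0(Y)\bigr).
\]

\begin{definition}
A \emph{test curve} over $\cO'$ is a smooth affine $\cO'$-scheme $C$ of relative dimension one, together with an $\cO'$-morphism $C\to\cX_{\cO'}$.
\end{definition}

We will use two constructions.
\begin{enumerate}
\item[(T1)] Let $Z\subset Y_{\F'}$ be a smooth locally closed curve, and let $W\subset Z$ be a non-empty finite set of closed points. Near $W$, the curve is cut out by $d-1$ equations. Lifting them gives a test curve, locally closed in $\cX_{\cO'}$, whose special fibre is a neighbourhood of $W$ in $Z$. Applying this to graphs in $Y_{\F'}\times\PP^r$, we see that every morphism from a smooth curve to $Y_{\F'}$ lifts to a test curve, Zariski locally on the source.
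\item[(T2)] Let $y\in Y(\F')$. Choose an affine neighbourhood $U\subset\cX_{\cO'}$ of $y$ and an \'etale map $\xi:U\to\Aff^d_{\cO'}$ with $\xi(y)=0$. A polynomial map $\gamma:\Aff^1_{\cO'}\to\Aff^d_{\cO'}$ with $\gamma(0)\equiv0 \pmod\pi$ gives a test curve $C_\gamma=U\times_{\Aff^d}\Aff^1$, with an \'etale coordinate $t$. The residue disc of $(y,0)$ maps to the residue disc of $y$ by $t\mapsto\gamma(t)$.
\end{enumerate}

The next lemma is in the spirit of Bloch's appendix to \cite{EW16}.

\begin{lemma}\label{lem:lift}
Every rationally trivial zero-cycle on $Y$ is the specialization of a rationally trivial zero-cycle on $X$.
\end{lemma}
\begin{proof}
It suffices to treat the divisor of a rational function $g$ on the normalization $Z$ of an integral curve in $Y$. After replacing $\cX$ by $\cX\times\PP^r$, we may assume that $Z$ is a closed subscheme of $Y$. Choose $C$ as in (T1), with special fibre $Z^\circ\subset Z$. Let $\cC$ be the closure of $C$ in $\cX$. It is projective and flat over $\cO$, and its special fibre $\cC_0$ contains $Z^\circ$ as an open subscheme.

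Suppose first that $g$ is congruent to $1$ to sufficiently high order at each $b\in Z\smallsetminus Z^\circ$. Let $I_b\subset\cO_{\cC_0,b}$ be the ideal of germs supported on $Z$. It becomes the unit ideal at the generic point of $Z$, so its image in $\cO_{Z,b}$ is non-zero. Thus $g$ lifts to a unit in $1+I_b$. These lifts glue with $g$ on $Z^\circ$ and with $1$ on $\cC_0\smallsetminus Z$. Hence $\dv(g)$, which is supported in $Z^\circ$, is a principal Cartier divisor on $\cC_0$.

By Hensel's lemma, $\dv(g)$ lifts to a horizontal Cartier divisor $E$ on $\cC$ supported in $C$, and $\cO_{\cC}(E)$ is trivial on $\cC_0$. Let $L$ be a sufficiently ample line bundle on $\cC$. Choose a section of $L|_{\cC_0}$ that vanishes at no associated point, and lift it to sections of both $L$ and $L(E)$. The zero schemes $D_1,D_2$ of these lifts are finite and flat over $\cO$, with the same special fibre. The generic fibre of $E+D_1-D_2$ is therefore a rationally trivial cycle that specializes to $\dv(g)$.

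For general $g$, use (T1) twice to obtain open subsets $Z_1^\circ,Z_2^\circ$ that cover $Z$. By weak approximation, $g=g_1g_2$ with $g_i$ as close to $1$ as we wish at the points of $Z\smallsetminus Z_i^\circ$. The first case applies to each $g_i$.
\end{proof}

\begin{lemma}\label{lem:generators}
The group $S(X)$ is generated by the push-forwards of cycles $[x]-n[P]$ of the following form. There is a test curve $C$ over some $\cO'$ with an \'etale coordinate $t$, and $P\in C(\cO')$ satisfies $t(P)=0$. The closed point $x\in C_{k'}$ lies in the residue disc of $P$, the extension $k'(x)/k'$ is totally ramified of degree $n$, and $t(x)$ is a uniformizer of $k'(x)$.
\end{lemma}
\begin{proof}
These cycles specialize to zero. By Lemma \ref{lem:lift}, it is enough to show that they generate the kernel of $\spe$ on $Z_0(X)$.

Let $x$ be a closed point of $X$ with residue field $L$. Let $k'$ be the maximal unramified subextension of $L/k$, and let $\varpi$ be a uniformizer of $L$. In the coordinates of (T2) we have $\xi(x)=\gamma(\varpi)$ for some $\gamma$, because $\cO_L=\cO'[\varpi]$. Using $C_\gamma$, we may thus replace $[x]$ by a multiple of an unramified point.

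If $P,Q\in\cX(\cO')$ have the same reduction, then $[Q]-[P]$ has the required form with $n=1$: take $\gamma(t)=\xi(P)+t(\xi(Q)-\xi(P))/\pi$. Now fix, for each closed point $y\in Y$, one closed point $P_y\in X$ with $\spe(P_y)=y$. Modulo our cycles, every zero-cycle is a combination of the $P_y$, and $\spe$ is injective on such combinations.
\end{proof}

\subsection{Characters as integrals}

Let $z$ be a zero-cycle of degree zero supported in a residue disc of a test curve, and let $\eta$ be a regular $1$-form on the generic fibre. We write $\int_z\eta$ for the value on $z$ of a power series primitive of $\eta$.

\begin{lemma}\label{lem:integral}
Let $\chi$ be a character and let $C$ be a test curve over $\cO'$. There is a form $\eta_C\in H^0(C_{k'},\Omega^1)$ such that
\[
\chi_{k''}(z)=\psi_{k''}\Bigl(\int_z\eta_C\Bigr)
\]
for every $k''/k'$ and every degree zero cycle $z$ on $C_{k''}$ supported in the residue disc of some $P\in C(\cO'')$.
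\end{lemma}
\begin{proof}
Let $\widetilde C$ be the smooth compactification of $C_{k'}$. Let $J=\Pic^0_{\widetilde C/k'}$, with N\'eron model $\cJ$. The classes of $k'$-rational divisors form a subgroup of $J(k')$, and the quotient has finite exponent. So the pull-back of $\chi_{k'}$ to this subgroup extends to a homomorphism $J(k')\to\Q/\Z$ of finite order. On $\widehat\cJ(\m')\cong\m'\Lie\cJ$ it has the form $a\mapsto\psi_{k'}(\langle\eta_C,\log a\rangle)$, for some $\eta_C$ in $(\Lie J)^\vee=H^0(\widetilde C,\Omega^1)$.

By the N\'eron mapping property, the Abel--Jacobi map based at $P$ extends to the component of $C_{\cO''}$ containing $P$. It therefore sends the residue disc of $P$ into $\widehat\cJ$. Summing over the geometric points of $z$, we get $[z]\in\widehat\cJ(\m'')$ and $\langle\eta_C,\log[z]\rangle=\int_z\eta_C$. The formula follows because $\log$ commutes with the trace from $k''$ to $k'$.
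\end{proof}

The form $\eta_C$ is not unique, and any choice will do in what follows.

\begin{definition}
Let $N\geq0$. A character $\chi$ has \emph{level at most $N$} if $\chi_{k'}(P)=\chi_{k'}(Q)$ for all $k'$ and all $P,Q\in\cX(\cO')$ that are congruent modulo $\pi^{N+1}$.
\end{definition}

\begin{lemma}\label{lem:level}
A character has level at most $N$ if and only if $\pi^{N+1}\eta_C$ is regular on $C$ for every test curve $C$.
\end{lemma}
\begin{proof}
Let $\beta$ be a regular form on $C$, with expansion $\sum_{j\geq1}b_jt^{j-1}dt$ at a section $P$. Let $Q$ be the point of the same residue disc with $t(Q)=\pi^mc$, where $m\geq1$ and $c\in\cO^{\nr}$. By \eqref{eq:estimate},
\begin{equation}\label{eq:leading}
\int_P^Q\beta\equiv\pi^mb_1c\pmod{\pi^{m+1}}.
\end{equation}
If $\pi^{N+1}\eta_C$ is not regular, then $\eta_C=\pi^{-m-1}\beta$ with $m\geq N+1$ and with $\beta$ regular and non-zero modulo $\pi$. Choose $P$ over some $\cO''$ with $b_1$ a unit. Then $\chi_{k''}(Q)-\chi_{k''}(P)=\bar\psi_{k''}(\bar b_1\bar c)$ is non-zero for some $c\in\cO''$, so $\chi$ does not have level at most $N$.

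Conversely, two sections of $\cX$ that are congruent modulo $\pi^{N+1}$ are the points $t=0$ and $t=\pi^{N+1}$ of some $C_\gamma$ with $\gamma$ of degree at most one. Now apply \eqref{eq:leading} to $\beta=\pi^{N+1}\eta_{C_\gamma}$.
\end{proof}

\begin{proposition}\label{prop:level}
The group $S(X)$ is $\ell$-divisible for every prime $\ell\neq p$. A character $\chi$ vanishes on $S(X)$ if and only if it has level at most $0$. If $p\chi$ vanishes on $S(X)$, then $\chi$ has level at most $e$.
\end{proposition}
\begin{proof}
Let $z=[x]-n[P]$ be as in Lemma \ref{lem:generators}. We may take $C$ connected. Then $\widetilde C$ is connected and has a rational point, so all of $J(k')$ maps to $\CH_0(X)$. By the proof of Lemma \ref{lem:integral}, $[z]$ lies in the pro-$p$ group $\widehat\cJ(\m')$. The group $F^1(Y)$ is finite \cite{KS83}, so the kernel of $\widehat\cJ(\m')\to F^1(Y)$ is an open subgroup. It contains $[z]$, maps to $S(X)$, and is $\ell$-divisible. This proves the first claim.

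A character that vanishes on $S(X)$ clearly has level at most $0$. Conversely, suppose that $\chi$ has level at most $0$. Then $\pi\eta_C=\sum b_jt^{j-1}dt$ with $b_j\in\cO'$, and
\[
\int_z\pi\eta_C=\sum_{j\geq1}b_js_j/j,\qquad s_j=\Tr_{k'(x)/k'}\bigl(t(x)^j\bigr).
\]
The conjugates $\varpi_i$ of $t(x)$ are the roots of an Eisenstein polynomial. Hence
\[
-\sum_{j\geq1}\frac{s_j}{j}T^j=\log\prod_i(1-\varpi_iT)\in\log\bigl(1+\pi T\cO'[T]\bigr)\subset\pi\cO'[[T]].
\]
So $\int_z\eta_C\in\cO'$ and $\chi_{k'}(z)=0$. This proves the second claim.

If $p\chi$ vanishes on $S(X)$, then Lemma \ref{lem:level} applied to $p\chi$ shows that every $p\pi\eta_C$ is regular. The same lemma applied to $\chi$ gives the last claim.
\end{proof}

\section{The leading form of a character}\label{sec:form}

In this section $\chi$ is a character of level at most $N$, where $1\leq N\leq p-2$. For a test curve $C$, let $\beta_C$ be the reduction modulo $\pi$ of the regular form $\pi^{N+1}\eta_C$. We will show that all the $\beta_C$ are pulled back from one regular $1$-form on $Y$.

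\subsection{Construction at a point}

Let $P\in\cX(\cO')$ have reduction $y$, and let $\tau$ be an $\F'$-rational tangent vector to $Y$ at $y$. The tangent space acts on the lifts to $\cO'/\pi^{N+1}$ of $P\bmod\pi^N$. We write $P+\pi^N\tau$ for any section of $\cX$ that lifts the translate of $P$ by $\tau$.

By (T2), the pair $(P,\tau)$ is the image of a section and a tangent vector on some test curve $C$ over $\cO'$. Let $h(P,\tau)\in\F'$ be the value of $\beta_C$ on that tangent vector. By Lemma \ref{lem:integral} and \eqref{eq:leading},
\begin{equation}\label{eq:h}
\chi_{k''}(P+\pi^Nc\tau)-\chi_{k''}(P)=\bar\psi_{k''}\bigl(c\,h(P,\tau)\bigr)
\qquad\text{for all }k''/k'\text{ and }c\in\F''.
\end{equation}
The trace pairing is non-degenerate, so \eqref{eq:h} determines $h(P,\tau)$. Thus $h(P,\tau)\in\bar\F$ is independent of $C$ and of $k'$. It is equivariant for $\Gal(\bar\F/\F)$, and $h(P,c\tau)=c\,h(P,\tau)$.

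\begin{lemma}\label{lem:pointwise}
The value $h(P,\tau)$ depends only on $y$ and $\tau$, and it is linear in $\tau$.
\end{lemma}
\begin{proof}
Use the coordinates of (T2) to identify the $\cO^{\nr}$-points that reduce to $y$ with $(\pi\cO^{\nr})^d$. We use the same letter for a vector over $\cO^{\nr}$ and for its reduction.

On the curve $\gamma(t)=a+t\tau+t^2w$, the sections $t=0$ and $t=\pi$ have the same reduction. Hence $h(a+\pi\tau+\pi^2w,\tau)=h(a,\tau)$. As $a$ and $w$ are arbitrary, $h(a,\tau)$ depends on $a$ only modulo $\pi^2$. We may therefore put $\lambda(v,\tau)=h(\pi v,\tau)$ for $v,\tau\in\bar\F^d$, and then
\begin{equation}\label{eq:line}
\lambda(v+\tau,\tau)=\lambda(v,\tau).
\end{equation}

Suppose that $N=1$. For $v\in\F'^d$, put $f(v)=\chi_{k'}(\pi v)-\chi_{k'}(0)$. By \eqref{eq:h} and \eqref{eq:line}, we have $f(v+\tau)+f(v-\tau)=2f(v)$. Since $p$ is odd and $f(0)=0$, the function $f$ is additive. So $\bar\psi_{k'}(c\lambda(v,\tau))=f(c\tau)$ is independent of $v$ and additive in $\tau$. This proves the lemma for $N=1$.

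Suppose now that $N\geq2$. Translating $P$ by $\pi^N\tau$ does not change $h(P,-)$, so \eqref{eq:h} shows that $\lambda(v,\tau)$ is linear in $\tau$. Put $g(v,\tau)=\lambda(v,\tau)-\lambda(0,\tau)$. By \eqref{eq:line}, we have $g(v,v)=0$ and $g(w,w-v)=g(v,w-v)$. Hence $g(v,w)=-g(w,v)$, and $g$ is bilinear. It remains to prove that $g=0$.

Take $v,\tau\in\cO'^d$, and consider the curves $\gamma_0(t)=tv$ and $\gamma_1(t)=tv+t^N\tau$. For $\zeta\in\mu_{p-1}\subset\Z_p^\times$, we compute $\chi_{k'}(\gamma_1(\pi\zeta))-\chi_{k'}(\gamma_0(\pi\zeta))$ in two ways: by \eqref{eq:h}, and by integrating along each curve from $t=0$. This gives the following identity in $\Q_p/\Z_p$, with $b_j\in\cO'$ independent of $\zeta$:
\[
\zeta^N\bar\psi_{k'}\bigl(\lambda(0,\tau)\bigr)+\zeta^{N+1}\bar\psi_{k'}\bigl(g(v,\tau)\bigr)
=\sum_{j\geq1}\zeta^j\,\psi_{k'}\bigl(\pi^{j-N-1}b_j/j\bigr).
\]
Multiply by $\zeta^{-N-1}$ and average over $\zeta$. The left side becomes $\bar\psi_{k'}(g(v,\tau))$. On the right, only the terms with $j\equiv N+1\pmod{p-1}$ remain. Since $N+1\leq p-1$, these have $j=N+1$ or $j\geq N+p$. Such a term vanishes if $p\nmid j$. If $p\mid j$, then $j\geq2p$, so $j-e\,v_p(j)\geq p>N+1$ and the term again vanishes. Thus $\bar\psi_{k'}(g(v,\tau))=0$. Replacing $\tau$ by its scalar multiples gives $g(v,\tau)=0$.
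\end{proof}

\subsection{Regularity along curves in characteristic \texorpdfstring{$p$}{p}}

A \emph{pointwise form} on a smooth variety over $\bar\F$ is an arbitrary choice of a cotangent vector at each closed point. Pointwise forms can be pulled back by morphisms. Lemma \ref{lem:pointwise} says that $h$ is a pointwise form on $\bar Y$.

\begin{lemma}\label{lem:affine}
Let $H=\sum H_i\,dx_i$ be a pointwise form on $\Aff^d_{\bar\F}$, and let $r\geq0$. Suppose that, for every polynomial map $\gamma:\Aff^1\to\Aff^d$ of degree at most $p$, the function $\gamma^*H/dt$ is a polynomial of degree at most $r$. Then every $H_i$ is a polynomial.
\end{lemma}
\begin{proof}
Write points as $(x,w)$ with $w\in\bar\F^{d-1}$. For a vector $w$, let $w^p$ denote its coordinatewise $p$-th power. The lines on which $w$ is constant show that $H_1(x,w)=\sum_{j=0}^rc_j(w)x^j$ for some functions $c_j$.

Let $w(t)$ have degree at most one, let $b\in\bar\F$, and take $\gamma(t)=(t+b,w(t)^p)$. Its derivative is $(1,0,\dots,0)$. So
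\[
\sum_{j=0}^rc_j\bigl(w(t)^p\bigr)(t+b)^j
\]
is a polynomial in $t$ of degree at most $r$. By interpolation in $b$, the same holds for the coefficient $\sum_{j\geq i}\binom ji c_j(w(t)^p)t^{j-i}$ of each $b^i$. By descending induction, $c_i(w(t)^p)$ is a polynomial of degree at most $2r-i$.

Thus $w\mapsto c_i(w^p)$ is a polynomial of bounded degree in each variable separately. By Lagrange interpolation it is a polynomial. The other coordinates are treated in the same way, so there are polynomials $G_i$ with $H_i(a^p)=G_i(a)$ for all $a\in\bar\F^d$.

Now restrict $H$ to the line $t\mapsto a^p+tu^p$, and put $t=s^p$. We find that $\sum_iu_i^pG_i(a+su)$ is a polynomial in $s^p$. Its derivative at $s=0$ therefore vanishes:
\[
\sum_{i,j}u_i^pu_j\,\partial_jG_i(a)=0\qquad\text{for all }a,u\in\bar\F^d.
\]
The monomials $u_i^pu_j$ are distinct, so every $\partial_jG_i$ is zero. Hence $G_i$ is a polynomial in the $p$-th powers of the variables, and $H_i$ is a polynomial.
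\end{proof}

\begin{proposition}\label{prop:regular}
Let $h$ be a pointwise form on $\bar Y$ whose pull-back under every morphism from a smooth curve is regular. Then $h$ is regular.
\end{proposition}
\begin{proof}
Choose a finite, generically \'etale map $\rho:\bar Y\to\PP^d$. Choose a non-zero polynomial $\Delta$ such that $\rho$ is \'etale over $U=\{\Delta\neq0\}\subset\Aff^d$. Let $g$ be a regular function on $\rho^{-1}(\Aff^d)$; it extends to a section of $\rho^*\cO(m)$ for some $m$. Define a pointwise form on $U$ by
\[
h_g(a)=\sum_{\rho(y)=a}g(y)h(y),
\]
where $\rho$ is used to identify cotangent spaces. Let $H$ equal $\Delta h_g$ on $U$ and zero on $\Aff^d\smallsetminus U$.

We check the hypothesis of Lemma \ref{lem:affine}. Let $\gamma$ have degree $\delta\leq p$. We may assume that it is non-constant and meets $U$, since otherwise $\gamma^*H=0$. Let $Z$ be the normalization of $(\PP^1\times_{\PP^d}\bar Y)_{\mathrm{red}}$, which is finite and generically \'etale over $\PP^1$. At every point of $\Aff^1$ we have
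\[
\gamma^*H=(\Delta\circ\gamma)\,\Tr_{Z/\PP^1}(g\,h|_Z).
\]
The form $h|_Z$ is regular on all of $Z$, so the trace is a section of $\Omega^1_{\PP^1}(m\delta\cdot\infty)$. Hence $\gamma^*H/dt$ is a polynomial of degree at most $p(m+\deg\Delta)$.

It follows that every $h_g$ is regular on $U$. Locally on $U$, choose a basis $(g_\alpha)$ of $\rho_*\cO_{\bar Y}$ among the functions $g$, and let $(g_\alpha^*)$ be the dual basis for the trace form. Then $h=\sum_\alpha g_\alpha^*\,\rho^*h_{g_\alpha}$. So $h$ agrees on $V=\rho^{-1}(U)$ with a regular form $\omega$.

Suppose that $\omega$ has a pole along a prime divisor of $\bar Y$. Take a smooth curve through a general point of this divisor, with a general tangent direction. The restriction of $\omega$ to this curve has a pole, although it agrees generically with the regular restriction of $h$. This is a contradiction, so $\omega$ is regular on $\bar Y$. Finally, every non-zero tangent vector is tangent to a smooth connected curve that meets $V$. Restricting to such curves gives $h=\omega$ everywhere.
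\end{proof}

\subsection{A bound for the kernel of specialization}

\begin{proposition}\label{prop:bound}
We have $\dim_{\F_p}S(X)/p\leq[k:\Q_p]\,h^0(Y,\Omega^1)$.
\end{proposition}
\begin{proof}
Let $\Lambda_N$ be the group of characters of level at most $N$. Let $1\leq N\leq e$ and $\chi\in\Lambda_N$. The pointwise form $h$ attached to $\chi$ pulls back to $\beta_C$ on the special fibre of every test curve. By (T1) and Proposition \ref{prop:regular}, it is regular. Being Galois equivariant, it lies in $H^0(Y,\Omega^1)$. By \eqref{eq:h}, the map $\chi\mapsto h$ is a homomorphism with kernel $\Lambda_{N-1}$. Therefore
\[
\#(\Lambda_e/\Lambda_0)\leq\bigl(\#H^0(Y,\Omega^1)\bigr)^e.
\]

Every homomorphism $S(X)\to\frac1p\Z/\Z$ extends to a homomorphism $\CH_0(X)\to\Q/\Z$. The extension has finite order, because $\CH_0(Y)$ is finitely generated \cite{KS83}. By Proposition \ref{prop:level}, $\Hom(S(X),\Z/p)$ is thus isomorphic to a subgroup of $\Lambda_e/\Lambda_0$. The bound follows, since $[k:\Q_p]=e\,[\F:\F_p]$.
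\end{proof}

\section{The Albanese kernel for small ramification}\label{sec:small}

We now compare Proposition \ref{prop:bound} with the contribution of $A=\Alb_X$. Two theorems of Raynaud are needed, both valid for $e<p-1$.
\begin{enumerate}
\item[(R1)] A finite flat commutative $\cO$-group scheme is determined by its generic fibre \cite[\S 3.3]{Ray74}.
\item[(R2)] A short exact sequence of abelian varieties over $k$ with good reduction extends to a short exact sequence of abelian schemes over $\cO$ \cite[\S 7.5, Theorem 4]{BLR90}.
\end{enumerate}
Recall also that a variety with good reduction has a zero-cycle of degree one, by the Lang--Weil estimates and Hensel's lemma.

\begin{lemma}\label{lem:albanese}
The variety $A$ extends to an abelian scheme $\cA$ whose special fibre is $\Alb_Y$. The maps $S(X)\to\widehat\cA(\m)$ and $F^1(X)\to A(k)$ are surjective.
\end{lemma}
\begin{proof}
By Bertini's theorem over finite fields \cite{Poo04}, there is a smooth curve in $Y$ cut out by $d-1$ ample hypersurfaces, which we may take of large degree. Lifting them gives a smooth projective $\cO$-curve $\cC\subset\cX$ with geometrically connected fibres. Let $\cJ$ be its Jacobian.

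By the Lefschetz theorem for fundamental groups, $\cJ_k\to A$ is surjective with connected kernel. So $A$ has good reduction, and by (R2) the map $\cJ\to\cA$ is smooth with kernel an abelian scheme $\mathcal P$. Hence $\widehat\cJ(\m)\to\widehat\cA(\m)$ is surjective. By Lang's theorem and Hensel's lemma, so is $\cJ(\cO)\to\cA(\cO)$. Since $\cJ(\cO)=F^1(\cC_k)$ and $\widehat\cJ(\m)=S(\cC_k)$, this proves both surjectivity statements.

On special fibres we have a factorization $\cJ_\F\twoheadrightarrow\Alb_Y\to\cA_\F$. The second map is an isogeny, because $X$ and $Y$ have the same first Betti number. So the abelian variety $\mathcal P_\F$ maps to zero in $\Alb_Y$, and the isogeny is an isomorphism.
\end{proof}

\begin{theorem}\label{thm:small}
Suppose that $e<p-1$. Then $F^2(X)\to F^2(Y)$ is surjective. Its kernel $S^2(X)$ is $\ell$-divisible for every prime $\ell\neq p$, and
\[
\dim_{\F_p}S^2(X)/p\leq[k:\Q_p]\bigl(h^0(Y,\Omega^1)-q\bigr).
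\]
In particular, $S^2(X)$ is divisible if $h^0(Y,\Omega^1)=q$.
\end{theorem}
\begin{proof}
The Albanese maps give a morphism between the exact sequences
\[
0\to S(X)\to F^1(X)\to F^1(Y)\to0,\qquad
0\to\widehat\cA(\m)\to A(k)\to\Alb_Y(\F)\to0.
\]
By Lemma \ref{lem:albanese} and the snake lemma, $F^2(X)\to F^2(Y)$ is surjective and
\[
0\to S^2(X)\to S(X)\to\widehat\cA(\m)\to0
\]
is exact. The last term is a free $\Z_p$-module of rank $q[k:\Q_p]$, so this sequence stays exact modulo every prime. Now apply Propositions \ref{prop:level} and \ref{prop:bound}.
\end{proof}

From now on, put $H=\pi_1^{\ab}(\bar X)$. The Cartier dual of $H/n$ is $\Pic(\bar X)[n]$, and there is an exact sequence
\[
0\to M\to H\to TA\to0.
\]

\begin{corollary}\label{cor:torsionfree}
Suppose that $e<p-1$, that $\NS(\bar X)$ is torsion-free, and that $h^0(Y,\Omega^1)=q$. Then $F^2(X)$ is divisible.
\end{corollary}
\begin{proof}
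By Theorem \ref{thm:small}, we must show that $F^2(Y)=0$. Here $H=TA$. Specialization of fundamental groups makes $\pi_1^{\ab}(\bar Y)$ a quotient of the inertia coinvariants $H_I$.

The Tate module of the connected part of $\cA[p^\infty]$ has zero inertia coinvariants. Otherwise, some non-zero connected finite flat group scheme would have unramified generic fibre, contrary to (R1). Thus $H_I=T\cA_\F$.

By unramified class field theory \cite{KS83}, $F^1(Y)$ is the group of Frobenius coinvariants of $\pi_1^{\ab}(\bar Y)$. Its order is therefore at most that of the Frobenius coinvariants of $T\cA_\F$, which is $\#\cA(\F)$. Since $F^1(Y)\to\cA(\F)$ is surjective, it is bijective.
\end{proof}

For $e<p-1$, the corollary applies to every abelian variety with good reduction. It also applies to every K3 surface with good reduction, because K3 surfaces have no non-zero $1$-forms in any characteristic \cite{RuS76}.

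\section{Unramified fields and almost all places}\label{sec:unramified}

In Sections \ref{ssec:torsion} and \ref{ssec:structure}, we assume that $p$ is odd and that $k/\Q_p$ is unramified.

\subsection{Removing the torsion}\label{ssec:torsion}

\begin{proposition}\label{prop:torsionfree}
If $\NS(\bar X)$ is torsion-free, then $F^2(X)$ is divisible.
\end{proposition}
\begin{proof}
We follow an observation of J.~Newton, recorded for $q=0$ in \cite{BN23}. Since $H=TA$, the group $H^1(\bar X,\F_p)$ has dimension $2q$. Over an unramified base, mod $p$ \'etale cohomology of $\bar X$ and de Rham cohomology of $Y$ have the same dimension in degrees at most $p-2$ \cite{FM87}. So $\dim H^1_{\mathrm{dR}}(Y)=2q$.

As $Y$ lifts to $W_2(\F)$, its Hodge spectral sequence degenerates in degrees less than $p$ \cite{DI87}. Hence $h^0(Y,\Omega^1)+h^1(Y,\cO_Y)=2q$. Both terms are at least $q$ by semicontinuity, so both equal $q$. Corollary \ref{cor:torsionfree} now applies.
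\end{proof}

We reduce to this case by a variant of the Godeaux--Serre construction.

\begin{lemma}\label{lem:torsor}
For every $n\geq1$, there are a finite flat commutative $\cO$-group scheme $\cG_n$ with generic fibre $H/n$ and a $\cG_n$-torsor $\cT_n\to\cX$. The geometric generic fibre of $\cT_n$ is the cover defined by $\pi_1(\bar X)\to H/n$.
\end{lemma}
\begin{proof}
The scheme $\Pic^\tau_{\cX/\cO}$ is projective \cite[\S 8.4]{BLR90}. So the schematic closure $\mathcal N$ of $\Pic_{X/k}[n]$ in it is a finite flat group scheme. Let $\cG_n$ be the Cartier dual of $\mathcal N$.

Let $f$ be the structure map of $\cX$. By \cite[Proposition 6.2.1]{Ray70}, the fppf sheaf $R^1f_*\cG_n$ is the sheaf of homomorphisms $\mathcal N\to\Pic_{\cX/\cO}$. Moreover, $H^2_{\fppf}(\cO,\cG_n)=0$ \cite[III.1.1]{Mil06}. By the Leray spectral sequence, the inclusion of $\mathcal N$ comes from a torsor on $\cX$. Over $\bar k$, this torsor corresponds to the identity of $\Pic(\bar X)[n]$, so it is the stated cover.
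\end{proof}

\begin{lemma}\label{lem:twist}
There are an abelian scheme $\cB$ over $\cO$ and a $\cB$-torsor $\cX'\to\cX$, with $\cX'$ smooth and projective over $\cO$, whose generic fibres $B$ and $X'$ have the following properties.
\begin{enumerate}
\item The group $H'=\pi_1^{\ab}(\bar X')$ is torsion-free, and $0\to TB\to H'\to H\to0$ is exact.
\item The map $F^1(X')\to F^1(X)$ is surjective.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $n$ with $nM=0$, and put $G=H/n$. Every finite flat commutative group scheme over a local ring embeds in a projective abelian scheme \cite[Th\'eor\`eme 3.1.1]{BBM82}. Choose such an embedding $\cG_n\subset\cB$, and set $\cX'=(\cT_n\times\cB)/\cG_n$. This is a projective $\cO$-scheme and a $\cB$-torsor over $\cX$. It is therefore smooth, with geometrically connected fibres.

The variety $\bar X'$ is a connected $G$-cover of $\bar X\times(\bar B/G)$, and
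\[
\pi_1(\bar X')=\pi_1(\bar X)\times_G T(B/G).
\]
This group surjects onto $\pi_1(\bar X)$, and the second factor is abelian. So its commutator subgroup is that of $\pi_1(\bar X)$, and $H'=H\times_GT(B/G)$. This gives the exact sequence. The torsion subgroup of $H'$ is $\ker(M\to G)=M\cap nH=nM=0$.

For the second property, let $L/k$ be finite. A point of $X(L)$ extends to $\cX(\cO_L)$. Every $\cB$-torsor over $\cO_L$ is trivial, by Lang's theorem and Hensel's lemma. Thus every closed point of $X$ lifts to a point of $X'$ with the same residue field.
\end{proof}

\subsection{The structure of the Albanese kernel}\label{ssec:structure}

Evaluating the torsors $\cT_n$ at closed points and taking corestrictions gives the \'etale Abel--Jacobi map
\[
\alpha_X:F^1(X)\to\varprojlim_nH^1(k,H/n)=H^1(k,H).
\]
Two choices of $\cT_n$ differ on $X$ by a constant class. So $\alpha_X$ is independent of these choices, and it is compatible with push-forward. When $H=TA$, it is the Albanese map followed by the injective Kummer map $\delta:A(k)\to H^1(k,TA)$.

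\begin{theorem}\label{thm:unramified}
Let $p$ be odd, let $k/\Q_p$ be finite and unramified, and let $X/k$ have good reduction. Put $D=\ker\alpha_X$.
\begin{enumerate}
\item The group $D$ is divisible and is contained in $F^2(X)$.
\item The module $M$ extends to a unique finite flat $\cO$-group scheme $\cM$, and
\[
F^2(X)\cong D\oplus H^1_{\fppf}(\cO,\cM).
\]
\item The second summand is finite. It vanishes if and only if $M$ is unramified and $M(k)=0$.
\item The kernel in $\CH_0(X)$ of the pairing $\CH_0(X)\times\Br(X)\to\Q/\Z$ is $D$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $X'$ and $B$ as in Lemma \ref{lem:twist}, and put $A'=\Alb_{X'}$. Then $H'=TA'$. By Proposition \ref{prop:torsionfree} and Lemma \ref{lem:albanese}, the group $F^2(X')$ is divisible and $F^1(X')/F^2(X')=A'(k)$. Let $D_0\subset F^2(X)$ be the image of $F^2(X')$. It is divisible, so it maps to zero in the profinite group $H^1(k,H)$.

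The action of $B$ on $X'$ induces a homomorphism $\iota:B\to A'$, which on Tate modules is the inclusion $TB\subset H'$. Let $w$ be a zero-cycle of degree one on $X'$. For $b\in B(k)$, the cycle $b\cdot w-w$ has Albanese image $\iota(b)$ and pushes forward to zero on $X$. We therefore obtain maps
\begin{equation}\label{eq:composite}
A'(k)/\iota B(k)\twoheadrightarrow F^1(X)/D_0\xrightarrow{\ \alpha_X\ }H^1(k,H).
\end{equation}

We claim that their composite is injective. If $a\in A'(k)$ maps to zero, then $\delta(a)=\iota_*c$ for some $c\in H^1(k,TB)$. Since $\iota$ has finite kernel, there is a homomorphism $r:A'\to B$ such that $r\iota$ is multiplication by an integer $m\geq1$. Then $mc=\delta(r(a))$. The quotient $H^1(k,TB)/\delta B(k)$ is the Tate module of $H^1(k,B)$, so it is torsion-free. Hence $c=\delta(b)$ for some $b\in B(k)$, and $a=\iota(b)$. This proves the claim. It follows that $D=D_0$, which gives (1), and that the first map in \eqref{eq:composite} is an isomorphism.

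The map $TA'\to TA$ is surjective, so $B'=\ker(A'\to A)$ is an abelian variety. We have $TB'/TB=M$. Thus $\iota:B\to B'$ is an isogeny with kernel $M$, and
\[
F^2(X)/D\cong B'(k)/\iota B(k).
\]
The isogeny extends to an isogeny of abelian schemes $\cB\to\cB'$. Its kernel $\cM$ is finite and flat, and is unique by (R1). Since $H^1(\cO,\cB)=0$, we get $B'(k)/\iota B(k)\cong H^1_{\fppf}(\cO,\cM)$. A divisible subgroup is a direct summand, so (2) follows.

Isogenous abelian varieties over $\F$ have equally many points. Applying the snake lemma to the reduction sequences of $\cB$ and $\cB'$, and using the logarithm, we find
\[
\#\bigl(B'(k)/\iota B(k)\bigr)=\#M(k)\cdot\#\operatorname{coker}(\Lie\cB\to\Lie\cB').
\]
The last factor is $1$ exactly when $\cM$ is \'etale. By (R1), this happens exactly when $M$ is unramified. This proves (3).

Finally, $D$ pairs trivially with the torsion group $\Br(X)$. A cycle of non-zero degree is detected by $\Br(k)$. If $z\in F^1(X)\smallsetminus D$, then $\alpha_X(z)$ has non-zero image in some $H^1(k,H/n)$. By local Tate duality, this image has non-zero cup product with some $c\in H^1(k,\Pic(\bar X)[n])$. By the projection formula, the Brauer class $[\cT_n]\cup c$ pairs non-trivially with $z$. This proves (4).
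\end{proof}

Over these fields, one can therefore drop the hypothesis on the special fibre from Koll\'ar's theorem.

\begin{corollary}
Let $k$ be as in Theorem \ref{thm:unramified}. If $X/k$ has good reduction and $\bar X$ is rationally connected, then $\CH_0(X)\cong\Z$.
\end{corollary}
\begin{proof}
The variety $\bar X$ is simply connected, so $F^1(X)=D$ is divisible. It also has finite exponent \cite[Proposition 11]{CT05}, so it is zero.
\end{proof}

\subsection{Varieties over number fields}\label{ssec:global}

\begin{theorem}\label{thm:global}
Let $X$ be a smooth projective geometrically connected variety over a number field $K$. Let $\Sigma$ be the finite set of places that are archimedean, lie above $2$, are ramified over $\Q$, or are places of bad reduction for $X$.
\begin{enumerate}
\item If $\NS(\bar X)$ is torsion-free, then $F^2(X_{K_v})$ is divisible for all $v\notin\Sigma$.
\item If $\Pic(\bar X)$ is torsion-free, then $\deg:\CH_0(X_{K_v})/n\to\Z/n$ is an isomorphism for all $v\notin\Sigma$ and all $n\geq1$.
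\item If $\NS(\bar X)$ has non-zero torsion, then $F^2(X_{K_v})$ fails to be divisible at every place in a set of positive density.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (1) is Proposition \ref{prop:torsionfree}. In (2), the Albanese variety is zero and $\NS(\bar X)=\Pic(\bar X)$. So $F^1(X_{K_v})$ is divisible by (1), and $X_{K_v}$ has a zero-cycle of degree one. For (3), apply Theorem \ref{thm:unramified}(3) at the places outside $\Sigma$ that split completely in the splitting field of $M$.
\end{proof}

For instance, on a K3 surface over $\Q$, the local zero-cycles of degree zero form a divisible group at every odd prime of good reduction. In case (1), finiteness of the completed adelic Albanese kernel is reduced to the finitely many places in $\Sigma$, about which we make no claim.

We close by showing that the restrictions on $p$ and $e$ are necessary.

\begin{example}\label{ex:sharp}
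We use the known comparison of Galois symbols with Hilbert symbols; see \cite{Hir16} and \cite[\S 3]{Wil25}. Let $p$ be any prime and let $k=\Q_p(\mu_p)$, so that $e=p-1$. Choose an elliptic curve over $\F_p$ with trace of Frobenius $1$, and let $E/\Z_p$ be its canonical lift. Then $E[p]\cong\mu_p\times\Z/p$. The Kummer image of $E(k)$ is $H^1_{\fppf}(\cO_k,E[p])$, so it contains $H^1_{\fppf}(\cO_k,\mu_p)=\cO_k^\times/p$.

Put $X=(E\times E)_k$. By \cite{RS00}, $F^2(X)$ is the Somekawa group $K(k;E,E)$. The Galois symbol \cite[Proposition 1.5]{Som90} gives a homomorphism
\[
F^2(X)/p\to H^2(k,E[p]\otimes E[p])\to H^2(k,\mu_p^{\otimes2}),
\]
whose image contains the Hilbert symbol of any two units. The space $\cO_k^\times/p$ has dimension $p$, and its annihilator in $k^\times/p$ has dimension $1$. So some such symbol is non-zero, and $F^2(X)$ is not $p$-divisible.

On the other hand, $\NS(\bar X)$ is torsion-free, $h^0(Y,\Omega^1)=q=2$, and $F^2(Y)=0$. Thus Theorem \ref{thm:C} fails for $e=p-1$. For $p=2$ we have $k=\Q_2$. Hence neither Theorem \ref{thm:A} nor \cite[Conjecture 1.3]{GH21} holds at the prime $2$.
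\end{example}

\end{document}
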